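\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\usepackage{times}
\usepackage{fullpage}
\usepackage[linesnumbered,boxed,vlined,ruled]{algorithm2e}

\def\eps{\varepsilon}
\def\OPT{\mathrm{OPT}}
\def\LP{\mathrm{LP}}
\newcommand{\universe}{\mathsf{U}}
\newcommand{\Z}{\mathbb{Z}}
\newenvironment{proof}{\noindent {\bf Proof.}}{\hspace*{\fill}$\Box$\par\vspace{2mm}}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}

\title{Deterministic Combinatorial Auctions with Two Copies of Each Good}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Randomized truthful mechanisms for Combinatorial Auctions (CAs) with $m$ goods and $n$ subadditive bidders have achieved polylogarithmic approximation ratios since 2007. Deterministic ones have stayed near $\sqrt m$. Larger supplies are known to help, but for every constant number of copies of each good the published deterministic ratios are still polynomial in $m$.

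We show that two copies suffice. For every constant supply $b\ge 2$ we give a deterministic truthful mechanism for subadditive bidders with approximation ratio $\log^{O(1)}(mn)$ that asks polynomially many value and demand queries. The result extends to valuations with complementarities of constant size, and to CAs with verification and without money. The mechanism extracts its random choices from the bids. Disjoint groups of bidders supply hash functions to one another, and a digraph without short cycles guarantees that some group receives good ones. The second copy is then sold to one of the two highest bidders, in an auction that accounts exactly for what they could buy instead. Our bounds concern communication: the hash functions are not explicit, and the auctioneer does not run in polynomial time.
\end{abstract}

\section{Introduction}
Algorithmic Mechanism Design asks how much efficiency is lost when an algorithm must also give its agents a reason to tell the truth. For agents with multi-dimensional types, the best known answers usually rely on coin tosses. A random sample of the agents is set aside, prices are learned from their reports, and these prices are offered to everyone else. The guarantee then holds only on average, and the agents must trust the coins. Whether the coins are needed is one of the oldest questions of the area.

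The main test case is that of Combinatorial Auctions (CAs, for short), where $m$ goods are divided among $n$ bidders so as to maximize the social welfare. For subadditive bidders, a constant approximation is possible with polynomially many demand queries if incentives are ignored \cite{Fei09}. Randomized truthful mechanisms achieve $O((\log\log m)^3)$ \cite{AKS21}. The best deterministic truthful mechanism, even for submodular bidders, achieves $O(\sqrt{m/\log m})$ \cite{QW24}, which improves the $O(\sqrt m)$ bound of \cite{DNS05} only in a logarithmic factor.

Two ways around this gap have been studied. Bartal, Gonen and Nisan \cite{BGN03} let every good have $b\ge3$ copies and obtain a deterministic $O(b\, m^{1/(b-2)})$-approximation for general valuations. Fotakis, Krysta and Ventre \cite{FKV13} replace money by the verification of awarded bids and obtain a deterministic $O(b\,m^{1/b})$-approximation. Both ratios are polynomial in $m$ when $b$ is constant. In this paper we ask whether a constant supply is enough for determinism to come within polylogarithmic factors of randomization.

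\subsection{Our contribution}
We answer this question positively, already for two copies. For every supply $b\ge2$ we give a deterministic truthful mechanism for subadditive bidders with approximation ratio
\[
 b\cdot\log^{O(1)}(mn)
\]
that uses polynomially many value and demand queries (Theorems \ref{thm:approx} and \ref{thm:truthful}). The guarantee is purely multiplicative and holds on every instance. We assume no prior, no range for the values and no bound on the influence of a single bidder. To the best of our knowledge, no deterministic ratio of the form $m^{o(1)}$ has been published for any constant supply, even for submodular bidders and $n$ polynomial in $m$.

The same mechanism handles complementarities. If they involve at most $d$ goods, for instance if the valuations belong to the class MPH-$d$ of \cite{FFI15}, the ratio is $b\cdot\log^{O(d)}(mn)$. We also obtain these bounds without money, in the verification model of \cite{FKV13} (Theorem \ref{thm:nomoney}).

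The proof has two parts. The first builds a posted-price market on one copy of the goods. A group of bidders does well if it is offered a random set of goods at random prices, and we draw this randomness from the bids of \emph{other} groups. A group cannot choose the hash functions that it will face, but it knows which few of them would be bad for it. It therefore announces a \emph{seed} that has an arc to all those bad seeds in a fixed digraph. If each of nine groups received a bad seed, the announced seeds would contain a cycle of length at most nine. The digraph has no such cycle, so some group is served well. The groups, and the scale of the prices, are themselves read off the bids in such a way that no bidder affects her own offer.

This market says nothing about instances dominated by a few bidders, and the second part deals with those. It is tempting to sell the second copy of all the goods in a second-price auction, but this fails. Suppose that two bidders have the same huge value for one good. The winner gets zero utility from that auction, so she prefers any small bargain that the market offers her, and the valuable good stays unsold. The runner-up could step in only if she knew the value of that bargain exactly, and the bargain depends on her own bid. We build the market so that at most one of the two highest bidders has an offer in it, and so that this offer does not depend on the valuation of the other. The second copy can then be sold on the basis of exact net bids.

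Two limitations should be kept in mind. Our mechanism needs $b\ge2$, and we obtain no improved ratio for single supply. It is also efficient only in communication, which is the measure used in \cite{AKSW20,QW24}. It relies on hash tables whose existence we prove by the probabilistic method, and given these tables it runs in quasi-polynomial time. The exponent of the logarithm is large, and we have not tried to reduce it.

\subsection{Related work}
The best published deterministic mechanisms for subadditive bidders are maximal in range, and for single supply such mechanisms cannot beat $\sqrt m$ by more than a logarithmic factor with polynomial communication \cite{QW24}. With value queries alone, polynomial lower bounds hold for all deterministic truthful mechanisms \cite{DV16}. They also hold when the interactive protocol must have dominant strategies \cite{DRV22,Qiu26}. For the standard notion of truthfulness, which we use, a constant-factor separation from algorithms is known \cite{AKSW20}. The closest positive results are \cite{BGN03,FKV13}. Both treat the highest bidder separately, as we do.

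On the randomized side, polylogarithmic ratios go back to \cite{DNS06} for XOS bidders and to \cite{Dob07} for subadditive ones. The current bounds are $O(\log\log m)$ for XOS bidders \cite{RS26} and the bound of \cite{AKS21} quoted above. We borrow three standard tools from this literature: the supported sets of \cite{Dob07}, the offering of random subsets of goods as in \cite{KV12}, and the analysis of posted prices through revenue and utility \cite{DNS06,FGL15}.

Taking a bidder's random bits from the other bids is the idea behind the derandomization of auctions by hat guessing \cite{AFG05,BNW15}. Those papers maximize revenue from single-parameter bidders and lose an additive term. Here the guesses of different bidders must also be compatible, since a good cannot be sold more often than it exists. Digraphs of large girth in which every small set has a common in-neighbor were shown to exist in \cite{AHL15}, for an application to Nash equilibria. We give a direct construction because we need a bound on their size.

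\section{Model and preliminaries}\label{sec:model}
There is a set $\universe$ of $m$ goods, each available in $b$ copies, and a set $N=\{1,\dots,n\}$ of bidders. Bidder $i$ has a private monotone valuation $v_i:2^{\universe}\to\mathbb R_{\ge0}$ with $v_i(\emptyset)=0$. An allocation gives a set to each bidder and uses each good at most $b$ times. Its social welfare is the sum of the values of these sets, and $\OPT$ is the maximum welfare. A mechanism with money is \emph{truthful} if, whatever the others declare, each bidder maximizes her value minus her payment by declaring her true valuation. The protocol that evaluates such a mechanism has truthful answers as an ex-post Nash equilibrium.

By adding bidders of value zero we assume that $n\ge4$ is a power of two, and we set $\ell=\lceil\log_2(4mn)\rceil$. Let $x_i=v_i(\universe)$ and $X=\max_i x_i$. We \emph{rank} the bidders by decreasing $x_i$, breaking ties by index. The \emph{top} of a set of bidders is its highest-ranked member.

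\paragraph{Valuations and queries}
A value query asks for $v_i(S)$. A demand query posts prices $p$ on a set $R$ of goods and asks for a set $S\subseteq R$ maximizing $v_i(S)-p(S)$. Ties are broken by a fixed rule, and all answers are assumed to have polynomially many bits. Throughout, $d\ge1$ is a constant and $\gamma=2\lceil\log_2(4m)\rceil\le2\ell$.

\begin{definition}\label{def:support}
A \emph{support} of a set $T$ for a valuation $v$ assigns a weight $c(E)\ge0$ to every nonempty $E\subseteq T$ with $|E|\le d$, such that $c[S]:=\sum_{E\subseteq S}c(E)$ satisfies
\[
 c[S]\le v(S)\ \text{ for all } S\subseteq T, \qquad\text{and}\qquad c[T]\ge v(T)/\gamma .
\]
The valuation is \emph{$d$-supported} if every set has a support.
\end{definition}

We assume that all valuations are $d$-supported. An MPH-$d$ valuation is a maximum of functions of the form $c[\cdot]$, so it qualifies. This includes the multi-minded bidders of \cite{FKV13} whose sets have size at most $d$. A support can be communicated with $O(m^d)$ numbers. For subadditive bidders, the following known fact \cite{Dob07} shows that the usual queries suffice. We prove it in the appendix.

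\begin{lemma}\label{le:subadditive}
Every subadditive valuation is $1$-supported, and a support of any set can be found with $O(\log m)$ value and demand queries.
\end{lemma}

\paragraph{Certificates}
For $J\subseteq N$, let $\LP(J)$ be the optimum of the configuration program with \emph{one} copy of each good:
\[
 \max \sum_{i\in J,\,T}y_{i,T}\,v_i(T)\quad\text{s.t.}\quad \sum_T y_{i,T}\le1\ \ \forall i\in J,\qquad \sum_{i\in J}\sum_{T\ni e}y_{i,T}\le1\ \ \forall e\in\universe,\qquad y\ge0 .
\]
An optimal solution with polynomially many nonzero entries can be found deterministically with polynomially many demand and value queries to the bidders of $J$ \cite{NS06,BN09}. The function $\LP(\cdot)$ is monotone and subadditive. Dividing an allocation by $b$ shows that $\OPT\le b\cdot\LP(N)$.

For every interval $J$ of consecutive bidders we compute a \emph{certificate} as follows. We \emph{remove the top of $J$}, solve the program for the remaining bidders, and obtain a support $c_{i,T}$ for each pair with $y_{i,T}>0$. The certificate consists of the \emph{atoms} $(i,T,E)$, with weights $y_{i,T}\,c_{i,T}(E)$. Let $g(J)$ be its total weight. By the constraints of the program, the atoms of any one bidder weigh at most $X$ in total, and so do the atoms whose set $E$ contains any one good.

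The \emph{weight} of an interval $I$ is $w(I)=\max_{J\subseteq I}g(J)$, where $J$ ranges over intervals and $w(\emptyset)=0$. It is monotone, it is zero on single bidders, and it satisfies
\begin{equation}\label{eq:weight}
 w(I)\ \le\ \LP(I)\ \le\ X+2\ell\, w(I).
\end{equation}
Finally, a \emph{node} is a dyadic interval of $N$. The nodes form a complete binary tree, in which every path from the root has at most $\ell$ nodes.

\section{Seeds}\label{sec:seeds}
This section prepares the objects that replace coin tosses. They depend only on $m$, $n$ and $d$.

\subsection{A digraph without short cycles}
\begin{lemma}\label{le:digraph}
For every integer $D\ge2$ there is a digraph on a set $\Sigma$, with $\ln|\Sigma|=O(D^9\log D)$, such that
\begin{enumerate}
\item[(i)] there is no closed directed walk of length between $1$ and $9$;
\item[(ii)] for every $H\subseteq\Sigma$ with $|H|\le D$, some vertex has an arc to every member of $H$.
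\end{enumerate}
\end{lemma}
\begin{proof}
A vertex is a sequence $(S_0,\dots,S_9)$ of subsets of $\{1,\dots,10D^9\}$ such that $|S_0|=1$ and, for $r\ge1$, $|S_r|\le D^r$ and $S_r\cap S_0=\emptyset$. The bound on $|\Sigma|$ follows. There is an arc from $(S_r)_r$ to $(S'_r)_r$ if $S'_r\subseteq S_{r+1}$ for $0\le r\le8$.

A closed walk of length $r\le9$ through $(S_0,\dots,S_9)$ would give $S_0\subseteq S_r$, which proves (i). For (ii), let $S_{r+1}$ be the union of the sets $S'_r$ of the members of $H$, for $0\le r\le 8$. Then $|S_{r+1}|\le D^{r+1}$. These sets contain at most $9D^9$ elements altogether, so we can choose $S_0$ outside them.
\end{proof}

\subsection{Hash tables with few bad seeds}
Let $\mathcal L=\Z_3\times\{0,\dots,9\ell^2\}\times\Z_3$ be the set of \emph{labels}, and put
\[
 q=3^{-7}\bigl(|\mathcal L|^7(\ell+1)\bigr)^{-d},\qquad B=\lceil 64d\ell/q\rceil .
\]
Fix the digraph of Lemma \ref{le:digraph} with $D=14B$, and call its vertices \emph{seeds}. A \emph{key} is a triple consisting of a node, an element of $\Z_3$ and a seed. For each key $\kappa$ we will fix three tables:
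\[
 \lambda_\kappa:\universe\to\mathcal L\ \ \text{(labels)},\qquad
 \psi_\kappa:\universe\to\{0,\dots,\ell\}\ \ \text{(price levels)},\qquad
 \chi_\kappa:N\to\Z_3\ \ \text{(colors)} .
\]

A \emph{request} is a triple $(i,E,j)$, where $i\in N$, $E\subseteq\universe$ has between $1$ and $d$ goods, and $j:E\to\{0,\dots,\ell\}$. A \emph{test} is a sequence of seven distinct keys $\kappa_1,\dots,\kappa_7$, together with a label $a_s$ and a color $z_s$ for each $\kappa_s$. The request \emph{passes} the test if, for all $s$ and all $e\in E$,
\[
 \chi_{\kappa_s}(i)=z_s,\qquad \lambda_{\kappa_s}(e)=a_s,\qquad \psi_{\kappa_1}(e)=j(e).
\]
For uniformly random tables this happens with probability at least $q$.

Let $Q$ be the number of tests, and put
\[
 K=\lceil 32\ln Q/q\rceil,\qquad \delta=\frac1{4(d+1)K^2}.
\]
Since $\ln Q=O(\ell+\ln|\Sigma|)$, the quantities $1/q$, $B$, $K$ and $1/\delta$ are all $\ell^{O(d)}$. A probability distribution on requests is \emph{spread} if each bidder and each good occurs in a random request with probability at most $\delta$. A test is \emph{bad} for the distribution if a random request passes it with probability less than $q/8$.

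\begin{lemma}\label{le:tables}
The tables can be fixed so that, for every spread distribution, there is a set of at most $14B$ seeds that contains the seed of at least one key of every bad test.
\end{lemma}
\begin{proof}
A \emph{matching} is a sequence of $K$ requests with distinct bidders and pairwise disjoint sets of goods. A test is \emph{poor} for a sequence of $K$ requests if fewer than $qK/2$ of them pass it. Two tests are \emph{disjoint} if no seed occurs in both.

Choose all table entries independently and uniformly. The requests of a matching pass a given test independently, so by the Chernoff bound the test is poor with probability at most $e^{-qK/8}$. For pairwise disjoint tests these events are independent. There are at most $n(m(\ell+1))^d\le e^{2d\ell}$ requests. Hence the probability that some matching has $B$ pairwise disjoint poor tests is at most
\[
 e^{2d\ell K}\cdot Q^B\cdot e^{-BqK/8}\ \le\ e^{BqK/32+BqK/32-BqK/8}\ <\ 1 .
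\]
Fix tables for which no matching has $B$ such tests.

Suppose that a spread distribution has $2B$ pairwise disjoint bad tests, and draw $K$ independent requests from it. They fail to form a matching with probability at most $\binom K2(d+1)\delta\le1/8$. By Markov's inequality, each bad test fails to be poor with probability less than $1/4$. By Markov's inequality again, more than $B$ of the $2B$ tests fail to be poor with probability less than $1/2$. So some matching has $B$ pairwise disjoint poor tests, a contradiction.

A maximal family of pairwise disjoint bad tests therefore has fewer than $2B$ members. Its seeds form the required set.
\end{proof}

The point of the lemma is that $B$ does not depend on the number of seeds. Only the spread that we require does. This is why the digraph can be chosen after $B$.

\section{A market for the first copy}\label{sec:market}
In this section we sell one copy of each good. The market uses a fixed \emph{choice rule}, which takes a valuation $v$ and a set $R$ of goods with prices $p$, and returns a set $S^*\subseteq R$. We only need that
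\begin{equation}\label{eq:choice}
 v(S^*)\ge p(S^*)\qquad\text{and}\qquad v(S^*)\ge v(S)-p(S)\ \text{ for all } S\subseteq R .
\end{equation}
The answer to a demand query has both properties.

\subsection{Groups and witnesses}
Let $\Lambda=55\ell^3$. A \emph{scale} is an integer power $\tau$ of $\Lambda$, possibly a negative one, and its \emph{residue} $\rho(\tau)\in\Z_3$ is the exponent modulo $3$. An interval $I$ is \emph{$\tau$-heavy} if $w(I)\ge\tau$. A \emph{$\tau$-fork} is a node whose two children are both $\tau$-heavy. It is \emph{minimal} if it contains no other $\tau$-fork. The minimal $\tau$-forks are pairwise disjoint. The following counting lemma is proved in the appendix.

\begin{lemma}\label{le:count}
A node that contains $f$ minimal $\tau$-forks contains at most $\ell(f\ell+1)$ $\tau$-heavy nodes. If $X\le\tau$, every $\Lambda\tau$-heavy node contains at least nine minimal $\tau$-forks.
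\end{lemma}

\paragraph{Groups}
A \emph{$\tau$-site} is a right child $A$ whose left sibling is $\tau$-heavy. Its \emph{index} is the number of $\tau$-sites that start before it. Distinct right children start at distinct bidders, so distinct $\tau$-sites have distinct indices. The \emph{group} of the site is
\[
 G(\tau,A)=\{\,i\in A:\ w(A\cap[1,i-1])<\tau\,\}.
\]
This is an initial segment of $A$. If $A$ is $\tau$-heavy then so is its group, because either the group is all of $A$ or it is the $\tau$-heavy prefix that excludes the next bidder.

Groups of the same scale are disjoint. Indeed, if $A'\subsetneq A$ are $\tau$-sites, the left sibling of $A'$ lies in $A$ and precedes all of $A'$, so $G(\tau,A)$ does not meet $A'$. The \emph{post} of bidder $i$ is the pair $(\tau,A)$ with $i\in G(\tau,A)$ and $\tau$ as large as possible, if there is such a pair. The post and its index are determined by the bidders before $i$.

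\paragraph{Witnesses}
A \emph{witness} is a pair $\omega=(\tau,F)$ in which $F$ is a minimal $\tau$-fork. We order the witnesses by decreasing scale, and from left to right within a scale. For $Y\subseteq N$, let $W(Y)$ be the sequence of the first seven witnesses whose nodes are disjoint from $Y$. It is undefined if there are fewer than seven.

Each witness $\omega=(\tau,F)$ announces a seed, as follows. The right child $A$ of $F$ is a $\tau$-heavy site. Take the lexicographically first interval $J\subseteq G(\tau,A)$ with $g(J)\ge\tau$, and scale down the weights of its certificate so that they sum to $\tau$. Let $\deg(e)$ be the scaled weight of the atoms whose set $E$ contains $e$. Let $j(e)$ be the largest $j\in\{0,\dots,\ell\}$ with $\tau2^{-j}\ge\deg(e)$. Drawing an atom $(i,T,E)$ in proportion to its weight and returning $(i,E,j|_E)$ defines a distribution $\mu_\omega$ on requests. It is spread whenever $X\le\delta\tau$.

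If $\mu_\omega$ is spread, let $H_\omega$ be the set of seeds given by Lemma \ref{le:tables}, and let $\sigma_\omega$ be a seed with an arc to every member of $H_\omega$. Both are chosen by a fixed rule. Otherwise let $\sigma_\omega$ be a fixed default seed. The key of the witness is $(F,\rho(\tau),\sigma_\omega)$, and we write $\lambda_\omega,\psi_\omega,\chi_\omega$ for its tables.

Whether $(\tau,F)$ is a witness, and what its key is, depend only on the certificates of intervals inside $F$.

\subsection{The market}
Let $\eps=q/(48d)$. Algorithm \ref{alg:market} computes the offer made to bidder $i$. We let $S_i$ be her choice from that offer, with $S_i=\emptyset$ if she is inactive.

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{The offer to bidder $i$.}\label{alg:market}
Let $t$ be the top of $N\setminus\{i\}$. Call $i$ \emph{active} if she has a post $(\tau,A)$ and:\;
\hspace{12pt}(A1) the index of $A$ is at most $9\ell^2$;\;
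\hspace{12pt}(A2) $w([1,i-1])<\Lambda^2\tau$ and $w([i+1,n])<\Lambda^2\tau$;\;
\hspace{12pt}(A3) $W(\{i\})$ is defined, equals $W(A)$, and all its witnesses have scale at least $\tau/\Lambda$;\;
\hspace{12pt}(A4) $\chi_\omega(i)=\chi_\omega(t)+1$ for every $\omega\in W(A)$.\;
If $i$ is not active, offer her nothing and stop.\;
Her \emph{territory} is the set of goods $e$ with $\lambda_\omega(e)=(\rho(\tau),\mathrm{index}(A),\chi_\omega(i))$ for every $\omega\in W(A)$. Good $e$ costs $\eps\tau2^{-\psi_{\omega_1}(e)}$, where $\omega_1$ is the first witness of $W(A)$.\;
Her \emph{class} is the set of bidders $i'\in G(\tau,A)$ with $\chi_\omega(i')=\chi_\omega(i)$ for every $\omega\in W(A)$.\;
Simulate a sale of the territory at these prices to the members of the class that precede $i$, in increasing order, applying the choice rule to each. Offer the remaining goods to $i$ at the same prices.\;
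\end{algorithm}

The simulation includes all earlier members of the class, whether or not they are active. We first establish the properties that hold on every instance.

\begin{lemma}\label{le:independence}
The offer to $i$ does not depend on $v_i$. It also does not change if the top $t$ of $N\setminus\{i\}$ changes her valuation while remaining the top of $N\setminus\{i\}$.
\end{lemma}
\begin{proof}
Algorithm \ref{alg:market} uses three kinds of information: the identity of $t$, the certificates of intervals that do not contain $i$, and the choices of earlier members of the class of $i$. None of these involves $v_i$. If an interval contains $t$ but not $i$, then $t$ is its top and is removed before its certificate is computed. By (A4), $t$ is not in the class of an active bidder $i$.
\end{proof}

\begin{lemma}\label{le:common}
For any two active bidders $i$ and $i'$, the sequences $W(\{i\})$ and $W(\{i'\})$ share a witness. The scale of each of their posts is within a factor $\Lambda$ of the scale of this witness.
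\end{lemma}
\begin{proof}
Let $\tau$ be the scale of the post of $i$. Every fork has a child that does not contain $i$, so by (A2) no witness has scale $\Lambda^2\tau$ or more. By (A3), all witnesses up to the last one of $W(\{i\})$ therefore have scale $\tau/\Lambda$, $\tau$ or $\Lambda\tau$. At most one witness of each scale contains $i$. So at least four of the first seven witnesses overall belong to $W(\{i\})$. The same holds for $i'$, and $4+4>7$.
\end{proof}

\begin{lemma}\label{le:feasible}
The sets $S_1,\dots,S_n$ are pairwise disjoint. At most one of the two highest-ranked bidders is active.
\end{lemma}
\begin{proof}
Let $i\ne i'$ be active, and let $\omega$ be a shared witness. The exponents of the scales of their posts differ by at most two. So if their posts differ, then the residues or the indices differ. The two territories then require different values of $\lambda_\omega$ and are disjoint.

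Suppose that the posts are equal. By (A3) the two bidders use the same seven witnesses. If their colors differ under one of these, their territories are again disjoint. Otherwise they have the same class, territory and prices. The choice of the earlier bidder is then exactly the one simulated for the later bidder, so it is not offered again.

If $i$ and $i'$ are the two highest-ranked bidders, each is the top of the others. Condition (A4) would give $\chi_\omega(i)=\chi_\omega(i')+1$ and $\chi_\omega(i')=\chi_\omega(i)+1$, which is impossible in $\Z_3$.
\end{proof}

\subsection{The welfare of the market}
Let $V=\sum_iv_i(S_i)$.

\begin{theorem}\label{thm:market}
There is $\alpha=\ell^{O(d)}$ such that $\LP(N)\le\alpha\cdot\max\{V,X\}$ on every instance.
\end{theorem}
\begin{proof}
If $w(N)=0$, the claim follows from \eqref{eq:weight}. Otherwise let $\tau_1$ be the largest scale with $w(N)\ge\tau_1$, and let $\tau_0=\tau_1/\Lambda$. By \eqref{eq:weight},
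\[
 \LP(N)\le X+2\ell\Lambda^2\tau_0 .
\]
If $X>\delta\tau_0$ we are done. We assume that $X\le\delta\tau_0$ and prove that $V\ge\eps q\tau_0/32$, which suffices.

\medskip
\noindent\underline{Step 1: the first nine witnesses.}
Let $I^*$ be a $\tau_1$-heavy node whose last bidder is as early as possible. By Lemma \ref{le:count} it contains at least nine minimal $\tau_0$-forks. Hence the set $\Omega$ of the first nine witnesses exists, and its members have scale $\tau_1$ or $\tau_0$. Those of scale $\tau_0$ end no later than $I^*$ does. Every $\tau_1$-site has a $\tau_1$-heavy left sibling, so it starts after $I^*$ ends. Therefore:
\begin{equation}\label{eq:before}
 \text{every member of $\Omega$ of scale $\tau_0$ lies entirely before every $\tau_1$-site.}
\end{equation}

Fix $\omega=(\tau,F)\in\Omega$, let $A$ be the right child of $F$, and let $i\in G(\tau,A)$. We claim that the post of $i$ is $(\tau,A)$, that $i$ satisfies (A1)--(A3), and that $W(A)\subseteq\Omega$.

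There are no sites of scale above $\tau_1$. If $\tau=\tau_0$, then by \eqref{eq:before} bidder $i$ lies in no $\tau_1$-site. So her post is $(\tau,A)$.

The $\tau$-sites that start before $A$ have distinct $\tau$-heavy left siblings, all lying before $A$. The bidders before $A$ are partitioned into at most $\ell$ maximal nodes, which contain at most eight minimal $\tau$-forks in total. By Lemma \ref{le:count} they contain at most $8\ell^2+\ell^2$ $\tau$-heavy nodes. This gives (A1). Condition (A2) holds because $w(N)<\Lambda\tau_1\le\Lambda^2\tau$.

For (A3), we show that every member of $\Omega$ that meets $A$ contains $A$. Among those of scale $\tau$, only $\omega$ meets $A$. If $\tau=\tau_1$, no member of scale $\tau_0$ meets $A$, by \eqref{eq:before}. If $\tau=\tau_0$, a $\tau_1$-fork is also a $\tau_0$-fork, so by the minimality of $F$ it cannot lie inside $A$. Two nodes that meet are nested, so if it meets $A$ it contains $A$. Thus a member of $\Omega$ avoids $i$ exactly when it avoids $A$. At most one member of each scale contains $A$, so at least seven avoid it. It follows that $W(\{i\})=W(A)\subseteq\Omega$, and all these witnesses have scale at least $\tau_0\ge\tau/\Lambda$. The claim is proved.

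\medskip
\noindent\underline{Step 2: some witness receives a good test.}
Let $t^*$ be the top of $N$. To each $\omega=(\tau,F)\in\Omega$, with right child $A$, we associate the following test. Its keys are those of the witnesses $\omega'\in W(A)$, in order. They are distinct because only two consecutive scales occur. The color for $\omega'$ is $z=\chi_{\omega'}(t^*)+1$, and the label is $(\rho(\tau),\mathrm{index}(A),z)$.

Each $\mu_\omega$ is spread, since $X\le\delta\tau_0$. If the test of $\omega$ is bad for $\mu_\omega$, then $\sigma_{\omega'}\in H_\omega$ for some $\omega'\in W(A)\subseteq\Omega$. So there is an arc from $\sigma_\omega$ to $\sigma_{\omega'}$. If all nine tests were bad, following these arcs within $\Omega$ would give a closed walk of length at most nine, against Lemma \ref{le:digraph}. Fix an $\omega\in\Omega$ whose test is not bad. The atoms of its scaled certificate whose requests pass the test weigh at least $q\tau/8$.

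\medskip
\noindent\underline{Step 3: this witness yields the welfare.}
Let $C$ be the set of bidders in $G(\tau,A)$ that have the seven colors of the test. It does not contain $t^*$, so $t^*$ is the top of the others for every member of $C$. Hence all members of $C$ satisfy (A4), and by Step 1 they are all active. They form one class with one territory, and the sale simulated for this class is the one that actually takes place.

Put $p^*(e)=\eps\tau2^{-j(e)}$, with $j(\cdot)$ and $\deg(\cdot)$ as in the definition of $\mu_\omega$. Then
\[
 \eps\deg(e)\le p^*(e)\le2\eps\deg(e)+\eps\tau/m .
\]
Since $\sum_e\deg(e)\le d\tau$, we get $p^*(\universe)\le3d\eps\tau=q\tau/16$. Let $R$ be the set of goods of the territory that are posted at price $p^*(e)$, and let $Z\subseteq R$ be those chosen by members of $C$. Write $\Delta=\sum_{e\in Z}\deg(e)$. The first part of \eqref{eq:choice} gives
\begin{equation}\label{eq:revenue}
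 V\ge p^*(Z)\ge\eps\Delta .
\end{equation}

Let $y$ be the fractional solution behind the certificate. For $i\in C$ and any $T$ with $y_{i,T}>0$, the set $T\cap(R\setminus Z)$ was available to $i$. The second part of \eqref{eq:choice} gives
\[
 v_i(S_i)\ \ge\ c_{i,T}[T\cap(R\setminus Z)]-p^*(T).
\]
Multiply by $y_{i,T}$ and sum over $T$ and $i\in C$. The left side is at most $V$. The prices add up to at most $p^*(\universe)$, because $y$ uses each good at most once. A passing atom $(i,T,E)$ has $i\in C$ and $E\subseteq R$. Unless $E$ meets $Z$, it is counted on the right side with at least its scaled weight. The atoms that meet $Z$ have scaled weight at most $\Delta$. Therefore
\[
 V\ \ge\ q\tau/8-\Delta-q\tau/16 .
\]
Together with \eqref{eq:revenue}, this gives $(1+1/\eps)V\ge q\tau/16$. Hence $V\ge\eps q\tau_0/32$.
\end{proof}

\section{Upper bounds for supply at least two}\label{sec:upper}
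It remains to guarantee welfare $X$ as well as welfare $V$. We do so by giving a second copy of all the goods to a single bidder.

\subsection{CAs with money}
Here the choice rule of the market is the demand query. Let $u_i\ge0$ be the value of $S_i$ to bidder $i$ minus its price. If $i$ is inactive then $u_i=0$. The mechanism is Algorithm \ref{alg:money}.

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{The mechanism with money.}\label{alg:money}
Compute the certificates of all intervals, and then $S_i$ and $u_i$ for every bidder $i$.\;
Let $i_1,i_2,i_3$ be the three highest-ranked bidders, in this order.\;
Let $h$ be the bidder in $\{i_1,i_2\}$ with the larger net bid $x_h-u_h$, with ties going to $i_1$. Let $h'$ be the other one.\;
Give $\universe$ to $h$, from the second copy, at price $\max\{x_{i_3},\,x_{h'}-u_{h'}\}$.\;
Give every other bidder $i$ the set $S_i$, from the first copy, at its posted price.\;
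\end{algorithm}

\begin{theorem}\label{thm:approx}
For every supply $b\ge2$, Algorithm \ref{alg:money} outputs a feasible allocation and is a $b\cdot\log^{O(d)}(mn)$-approximation for $d$-supported bidders. It uses polynomial communication. For subadditive bidders, its ratio is $b\cdot\log^{O(1)}(mn)$ and it uses polynomially many value and demand queries.
\end{theorem}
\begin{proof}
By Lemma \ref{le:feasible}, each good is allocated at most twice. The welfare is at least $V$, because $v_h(\universe)\ge v_h(S_h)$. It is also at least $X$. This is clear if $h=i_1$. If $h=i_2$, the welfare is at least
\[
 x_{i_2}+v_{i_1}(S_{i_1})\ \ge\ x_{i_2}+u_{i_1}\ \ge\ x_{i_1}+u_{i_2}\ \ge\ X .
\]
The ratio now follows from Theorem \ref{thm:market} and $\OPT\le b\cdot\LP(N)$.

There are $O(n^2)$ certificates. Each needs one linear program and polynomially many supports. The posts, witnesses and seeds are functions of the certificates and need no further queries. Each set $S_i$ needs at most $n$ demand queries, and each $u_i$ one more value query. For subadditive bidders we apply Lemma \ref{le:subadditive} with $d=1$.
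\end{proof}

\begin{theorem}\label{thm:truthful}
Algorithm \ref{alg:money} is a deterministic truthful mechanism. Its payments are nonnegative, and every truthful bidder has nonnegative utility.
\end{theorem}
\begin{proof}
Fix a bidder $i$ and the declarations of the others. Let $t$ and $t'$ be the two highest-ranked bidders of $N\setminus\{i\}$, in this order. Let $\hat u$ be the value that $u_t$ takes when $i$ declares a valuation that makes her the top of $N\setminus\{t\}$. By Lemma \ref{le:independence}, applied to the offer to $t$, it does not matter which such valuation she declares. Put
\[
 P=\max\{x_{t'},\,x_t-\hat u\}.
\]
Consider the menu that consists of $\universe$ at price $P$ and of all subsets of the market offer to $i$ at their posted prices. It does not depend on the declaration of $i$. Whenever $i\in\{i_1,i_2\}$, the other bidder of this pair is $t$, and we have $i_3=t'$ and $u_t=\hat u$. So every declaration leads to an entry of the menu. It suffices to show that the true declaration leads to a best entry. The best market entry has utility $u_i$, and $\universe$ has utility $x_i-P$.

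\noindent\underline{Case 1: $i\notin\{i_1,i_2\}$.} Then $x_i\le x_{t'}\le P$, so $x_i-P\le0\le u_i$. The set $S_i$ that she receives is a best entry.

\noindent\underline{Case 2: $i=h'$.} Then $x_i-u_i\le x_t-u_t\le P$, so $S_i$ is again a best entry.

\noindent\underline{Case 3: $i=h$.} Then $x_i-u_i\ge x_t-u_t$. By Lemma \ref{le:feasible}, $u_i=0$ or $u_t=0$. If $u_i=0$, then $x_i-u_i=x_i\ge x_{t'}$. If $u_t=0$, then $x_i-u_i\ge x_t\ge x_{t'}$. In both cases $x_i-u_i\ge P$, so $\universe$ is a best entry.

All prices on the menu are nonnegative, and it contains the empty set at price zero.
\end{proof}

\subsection{CAs without money and with verification}
In the model of \cite{KV10,FKV13} there are no payments, and a bidder cannot declare more than her true value for the set that she is awarded. Her other declarations are unrestricted. A mechanism is truthful if no declaration permitted by this rule gives a bidder a more valuable set than the true declaration does.

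We treat prices as thresholds, as in \cite{FKV13}. Call a set $S$ \emph{affordable} if $v(S)\ge p(S)$, and let the choice rule return a most valuable affordable subset of the offer. This rule satisfies \eqref{eq:choice}: an affordable $S$ has $v(S^*)\ge v(S)$, and any other $S$ has $v(S)-p(S)<0$. Each application of the rule communicates one set. The mechanism runs the market with this rule, gives a second copy of $\universe$ to the top of $N$, and gives $S_i$ to every other bidder $i$.

\begin{theorem}\label{thm:nomoney}
For every supply $b\ge2$, this is a deterministic truthful mechanism without money and with verification for $d$-supported bidders. It uses polynomial communication and has approximation ratio $b\cdot\log^{O(d)}(mn)$. In particular, its ratio for subadditive bidders is $b\cdot\log^{O(1)}(mn)$.
\end{theorem}
\begin{proof}
The allocation is feasible by Lemma \ref{le:feasible}, and its welfare is at least $\max\{V,X\}$. The ratio and the communication are bounded as in Theorem \ref{thm:approx}.

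A bidder who is the top under her true declaration receives $\universe$ and cannot do better. Let $i$ be any other bidder. To become the top she would have to overbid on $\universe$, which is the set that she would then be awarded. So a permitted lie gives her a subset $S$ of her market offer, which does not depend on her declaration. Her declared value for $S$ is at least $p(S)$, and by verification so is her true value. Thus $S$ is affordable for $v_i$, and $v_i(S)\le v_i(S_i)$.
\end{proof}

For multi-minded bidders with sets of constant size, the greedy mechanism of \cite{FKV13} already does better. The new content of Theorem \ref{thm:nomoney} concerns bidders who value large sets, such as subadditive ones.

\subsection{Discussion}
The second copy is used only to give all the goods to one bidder while the market runs. It matters that this bidder receives exactly $\universe$. The set is fixed, so every bidder can tell who the highest of her competitors is, and the offers of the market can be made independent of that competitor. With a single copy, the winner would have to leave the market a part of the goods that depends on the seeds, and hence on the bids. Our argument does not survive this change.

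The tables of Lemma \ref{le:tables} have quasi-polynomial size. Given them, each seed can be found in quasi-polynomial time by enumerating the tests. We do not know whether a polylogarithmic ratio with constant supply is achievable in polynomial time with demand queries, or whether the dependence on $n$ can be removed.

\appendix
\section{Postponed proofs}
\subsection{Proof of Lemma \ref{le:subadditive}}
\begin{proof}
If $v(T)=0$, take all weights to be zero. Otherwise let $r=\lceil\log_2(2m)\rceil$, so that $\gamma=2(r+1)$. For $j=-1,0,\dots,r$, let $D_j\subseteq T$ be a demanded set at the uniform price $p_j=v(T)2^{-j}$, and let $\phi_j$ be its utility. Then $\phi_{-1}=0$ and $\phi_r\ge v(T)-mp_r\ge v(T)/2$. Buying $D_j$ at price $p_{j-1}=2p_j$ shows that $\phi_{j-1}\ge\phi_j-p_j|D_j|$. Summing,
\[
 \sum_{j=0}^r p_j|D_j|\ \ge\ v(T)/2 .
\]
So some $j$ has $p_j|D_j|\ge v(T)/\gamma$. For $S\subseteq D_j$, subadditivity and the optimality of $D_j$ give
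\[
 v(S)\ \ge\ v(D_j)-v(D_j\setminus S)\ \ge\ p_j|S| .
\]
By monotonicity, giving weight $p_j$ to each good of $D_j$ and weight zero to the other goods defines a support of $T$.
\end{proof}

\subsection{Proof of Lemma \ref{le:count}}
\begin{proof}
Let $I$ be a node that contains $f$ minimal $\tau$-forks. Since $w$ is monotone, the $\tau$-heavy nodes inside $I$, if there are any, form a subtree rooted at $I$. The nodes with two children in this subtree are exactly the $\tau$-forks inside $I$. Each of them is an ancestor of, or equal to, a minimal one, so there are at most $f\ell$ of them. The subtree therefore has at most $f\ell+1$ leaves and at most $\ell(f\ell+1)$ nodes.

Now suppose that $X\le\tau$, $w(I)\ge\Lambda\tau$ and $f\le8$. Then $I$ contains at most $9\ell^2$ $\tau$-heavy nodes. Single bidders have weight zero, so the maximal nodes inside $I$ that are not $\tau$-heavy partition $I$. Each of them is a child of a $\tau$-heavy node, so there are at most $18\ell^2$ of them. By \eqref{eq:weight}, each has $\LP$ value at most $X+2\ell\tau\le3\ell\tau$. Since $\LP(\cdot)$ is subadditive,
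\[
 w(I)\ \le\ \LP(I)\ \le\ 54\ell^3\tau\ <\ \Lambda\tau ,
\]
a contradiction.
\end{proof}

\end{document}
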